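\documentclass[10pt,oneside]{book}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\newtheorem{thmx}{Theorem}
\newtheorem{corx}[thmx]{Corollary}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fU}{\mathfrak U}
\newcommand{\TT}{\mathbf T}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Isom}{\operatorname{Isom}}
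\title{\textbf{A Berkovich Approach to the Fundamental Group of a Proper Rigid Space}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\chapter*{Abstract}
We prove that the \'etale fundamental group of a connected proper rigid space with projective reduction, over a complete algebraically closed extension of $\QQ_p$, is topologically finitely generated. No restriction is placed on the singularities, on $p$, or on the wild ramification of the covers. Such a space may contain no compact curve. We show that it always receives a curve that is compact modulo a free group of automorphisms of a larger ground field, and that covers of such a curve have the same monodromy groups as covers of an ordinary projective curve.

\chapter{Introduction}

\section{The Fundamental Group}

A compact complex manifold can be triangulated, so its fundamental group is finitely generated. Grothendieck proved the corresponding statement for proper schemes over an algebraically closed field by cutting down to curves \cite[Exp.~X]{SGA1}. Neither argument applies to a proper rigid space over $\mathbf C_p$. Its local pieces are far from simply connected, since a closed disc has infinitely many $\ZZ/p$-covers, and there may be no compact curve to cut down to.

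Using perfectoid spaces, Scholze proved that a smooth proper rigid space has finite cohomology with coefficients in $\ZZ/p$ \cite{Sch}. This shows that the maximal pro-$p$ quotient of its fundamental group is finitely generated. The whole group is expected to be finitely generated. This expectation is recorded by Achinger, H\"ubner, Lara and Stix \cite{AHLS}, who prove finite generation for a tame quotient. The difficulty lies in the covers that are wildly ramified along the special fibre of a formal model.

Fix a complete algebraically closed non-archimedean extension $K$ of $\QQ_p$, with valuation ring $K_{\le1}$. A proper rigid space over $K$ has \emph{projective reduction} if it has a formal model with projective special fibre. This is the analog of the K\"ahler condition proposed by Li \cite{Li}. It holds for the generic fibre of every formal lift of a projective variety in characteristic $p$, whether or not that lift is algebraic.

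\begin{thmx}[Finite generation -- Section \ref{sec-fg}]\label{A}
Let $X$ be a connected proper rigid space over $K$ with projective reduction. Then the profinite \'etale fundamental group $\pi_1(X)$ is topologically finitely generated.
\end{thmx}

\begin{corx}\label{B}
For $X$ as in Theorem \ref{A} there is an integer $e$ such that
\begin{enumerate}[(1)]
\item $X$ has at most $(N!)^e$ finite \'etale covers of degree $N$;
\item $\dim H^1(X,\mathbb L)\le e\cdot\operatorname{rank}\mathbb L$ for every local system $\mathbb L$ over every finite field, including $\mathbf F_p$.
\end{enumerate}
Moreover, a geometrically connected proper rigid space with projective reduction over a finite extension of $\QQ_p$ has topologically finitely generated arithmetic fundamental group.
\end{corx}

Our method does not reach spaces without projective reduction, and it does not address finite presentation.

\section{Twisted Curves}

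An ample line bundle on the special fibre need not lift to characteristic zero, but a power of it lifts modulo $p^2$. So there are many compact curves modulo $p^2$, although their lifting is obstructed. Take such a curve with many crossings, and unroll it along the crossings into an infinite tree of curves on which a free group $\Gamma$ acts. On the tree the obstruction can be pushed off to infinity. The resulting lifts are not periodic, but $\Gamma$ permutes them. Hence a generic lift \emph{is} periodic, provided that $\Gamma$ also acts on its field of definition. We call the result a \emph{twisted curve} (Definition \ref{def-twisted}).

\begin{thmx}[Lefschetz -- Propositions \ref{lifting} and \ref{lefschetz}]\label{C}
Let $X$ be as in Theorem \ref{A}, normal and of dimension at least two. There is a twisted curve $\Omega$ and a $\Gamma$-invariant map $\Omega\to X$ such that a finite \'etale cover of $X$ has a section as soon as its pullback to $\Omega$ has one.
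\end{thmx}

\begin{thmx}[Untwisting -- Theorem \ref{untwist}]\label{D}
For every twisted curve $\Omega$ there is a smooth projective curve $C'$ with the following property. For every equivariant cover of $\Omega$ of degree $N$ there is a cover of $C'$ of degree $N$ whose structure group reduces to exactly the same subgroups of $S_N$.
\end{thmx}

To prove Theorem \ref{D} we join $\Omega$ to an untwisted curve by a path of valuations, and show that the answer is locally constant along the path. Our starting point was Castano's thesis \cite{Cas}, where questions about non-archimedean spaces without finiteness hypotheses are reduced to valued fields and to the compact Hausdorff space $|S|$ that parametrizes them. We adopt that point of view and its notation, although we do not use its theorems.

Two further ingredients are needed. The first says that the covers of a tree of curves are locally algebraic, with a fixed set of punctures (Theorem \ref{RET}). It is a higher genus relative of the $p$-adic Riemann existence theorem of Gabber and L\"utkebohmert \cite{Lut, Ram}. The second says that a free permutation action on Gauss variables extends in only one way to the algebraic closure (Proposition \ref{unique}). It is a non-abelian Shapiro lemma, close in spirit to the uniqueness of generic types in difference fields \cite{CH}. The idea of killing obstructions by attaching many curves is borrowed from the theory of rationally connected varieties \cite{GHS}.

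\section{Organization}

Chapter \ref{ch-trees} studies covers of trees of curves. Chapter \ref{ch-twisted} adds the action on the ground field and proves Theorem \ref{D}. Chapter \ref{ch-rigid} proves Theorem \ref{C} and deduces Theorem \ref{A}.

\chapter{Trees of Curves}\label{ch-trees}

In this chapter and the next, $F$ is a complete algebraically closed extension of $\QQ_p$ with $|F^\times|=\mathbf R_{>0}$ and $|p|=1/p$. A \emph{field} $L$ is a complete algebraically closed valued extension of $F$, and a \emph{cover} is a finite \'etale morphism. Analytic spaces are Berkovich spaces. Connected spaces over a field are geometrically connected, so extending the field does not create new sections of a cover.

\section{Plumbing}

\begin{const}\label{plumb}
Fix a smooth projective curve $C$ over $F$, possibly disconnected. Fix $2r$ disjoint open unit discs in $C$, with coordinates $z_{\pm1},\dots,z_{\pm r}$, such that each component contains at least two of them. Let $W$ be the complement in $C$ of the discs $\{|z_{\pm i}|<|p|\}$. Choose one \emph{base point} in $W(F)$ on each component, outside the unit discs.

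Let $\Gamma$ be the free group on $\sigma_1,\dots,\sigma_r$. Its Cayley tree has edge set $E=\Gamma\times\{1,\dots,r\}$, where $(\gamma,i)$ joins $\gamma$ to $\gamma\sigma_i$. Given a field $L$ and $q\in L^E$ with all $|q_e|=|p|^2$, take a copy $\gamma W$ of $W_L$ for each $\gamma\in\Gamma$. For $e=(\gamma,i)$, glue the circle $|z_i|=|p|$ of $\gamma W$ to the circle $|z_{-i}|=|p|$ of $\gamma\sigma_iW$ by
\[
z_i\,z_{-i}=q_e .
\]
The result is a smooth analytic curve $\Omega=\Omega(L,q)$.

For a finite subtree $\Lambda\subset\Gamma$ let $\Omega_\Lambda$ be the union of the $\gamma W$ with $\gamma\in\Lambda$. Putting back the discs at its unglued circles gives a smooth projective curve $\overline\Omega_\Lambda$. Every component contains such a disc, so $\Omega_\Lambda$ is affinoid. Let $U_\Lambda$ be the algebraic curve $\overline\Omega_\Lambda$ minus the centres of these discs. These curves vary in families over the affinoid
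\[
\TT_\Lambda=\{(q_e)_{e\text{ an edge of }\Lambda}\ :\ |q_e|=|p|^2\}.
\]
The family $\overline\Omega_\Lambda$ is algebraic over $\cO(\TT_\Lambda)$, because the centres form a relatively ample divisor. We write $\Lambda_n$ for the ball of radius $n$ about $1$, and $\Omega_n$, $\overline\Omega_n$, $U_n$, $\TT_n$ for the corresponding spaces.
\end{const}

\begin{rem}[Hurwitz spaces]\label{hurwitz}
Consider a smooth projective family of curves over a noetherian $\QQ$-scheme $B$, with finitely many disjoint sections removed, and with base sections that meet every component of every fibre. A \emph{framed} cover is a cover trivialized along the base sections. Framed covers have no automorphisms, and those of degree $N$ are represented by a finite \'etale $B$-scheme \cite[Exp.~XIII]{SGA1}.
\end{rem}

\section{Sections in Families}

\begin{const}[Limits of fields]\label{limits}
Let $(L_j)_{j\in J}$ be fields and fix an ultrafilter on $J$. Write $\lim L_j$ for the ring of bounded families $(a_j)$ modulo those with $|a_j|\to0$ along the ultrafilter. It is again a field in our sense. If $S$ is affinoid, points $s_j\in S(L_j)$ define a point $s\in S(\lim L_j)$, and their images in $|S|$ converge to the image of $s$.

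If $S'\to S$ is a cover, taking limits identifies the ultraproduct of the finite fibres over the $s_j$ with the fibre over $s$. Indeed, this map is injective because the diagonal of $S'\times_SS'$ is open, and the two sets have the same cardinality.
\end{const}

\begin{lemma}\label{sections}
Let $S\to\TT_{\Lambda'}$ be a map from an affinoid over a field. Let $Z$ be a cover of $\Omega_{\Lambda',S}$ and $\tau$ a section of $Z$ over the base points. For a subtree $\Lambda\subset\Lambda'$, let $S_\Lambda\subset|S|$ be the set of $s$ such that the geometric fibre of $Z$ at $s$ has a section over $\Omega_\Lambda$ agreeing with $\tau$. Then
\begin{enumerate}[(1)]
\item $S_\Lambda$ is open;
\item if $\Lambda'$ contains all neighbours of $\Lambda$, the closure of $S_{\Lambda'}$ is contained in $S_\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A section agreeing with $\tau$ is unique, so it is defined over $\cH(s)$. It is cut out by an idempotent function on the affinoid $Z_s|_{\Omega_\Lambda}$. Approximate this idempotent by a function $u$ defined over a neighbourhood of $s$. By compactness $|u^2-u|<1$ over a smaller neighbourhood, and there $u$ is close to an idempotent. Near $s$ this idempotent cuts out a section agreeing with $\tau$.

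(2) Choose geometric points $s_j\in S(L_j)$ above $S_{\Lambda'}$ that converge, along an ultrafilter, to the given point of the closure. Put $L=\lim L_j$ and $s=\lim s_j$. Let $V\supset W$ be the complement in $C$ of the discs $\{|z_{\pm i}|<|p|^{3/2}\}$. For $\gamma\in\Lambda$, the inclusion of $\gamma W$ in $\Omega_{\Lambda'}$ extends to $V$.

Since $W$ lies in the interior of $V$, there is a surjection $F\langle T_1,\dots,T_m\rangle\to\cO(V)$ with $|T_a|<1$ on $W$. As $V$ is reduced and $F$ is algebraically closed, the ring of power-bounded functions on $V$ commutes with extension of the field. Hence a uniformly bounded family of functions on the $V_{L_j}$ is represented by power series with uniformly bounded coefficients. The coefficientwise limit converges on $W_L$. A bounded family of series in the kernel is a bounded combination of fixed generators of the kernel, so the limit does not depend on the choice of series. We obtain a ring homomorphism from bounded families to $\cO(W_L)$. It sends the specializations at the $s_j$ of a function on $V\times S$ to its specialization at $s$.

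Let $\tau_j$ be the section at $s_j$. Then $b\mapsto\lim\tau_j^*b$ is a section of $Z_s$ over $\gamma W$ that agrees with $\tau$. On a gluing circle the limit is computed coefficientwise on Laurent expansions. So the sections over adjacent copies of $W$ agree on the circle, and they glue.
\end{proof}

\section{A Liouville Theorem}

We quote two results on radii of convergence.
\begin{enumerate}
\item[(DR)] There is a constant $c=c(N,p)$ such that every cover of degree $N$ of the open unit disc, over any field, splits on the disc of radius $\exp(-c)$ about the origin \cite{DR, Lut}; see also \cite{Ram}.
\item[(KX)] Let $M$ be the completion of $L(t)$ for the Gauss norm, with the derivation $\partial=d/dt$. Consider a $\partial$-differential module of rank $N$ on a closed annulus over $M$, where $\partial$ kills the coordinate of the annulus. Along the skeleton, minus the logarithm of the generic $\partial$-radius of convergence is continuous, convex and piecewise affine, with slopes in $\frac1{N!}\ZZ$ \cite[\S2.2]{KX}.
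\end{enumerate}

\begin{prop}\label{liouville}
For all $n$ and $N$ there is $R>n$ with the following property. Let $(L,q)$ be arbitrary, let $S$ be a connected regular affinoid curve over $L$, and let $Z$ be a cover of $\Omega_R\times S$ of degree $N$. Then the covers $Z_b|_{\Omega_n}$, for $b\in S(L)$, are all isomorphic.
\end{prop}

\begin{proof}
Choose $R$ with $(R-n-1)\log p>N!\,c$. Every path from $\Omega_{n+1}$ to the boundary of $\Omega_R$ then has length greater than $N!\,c$. After replacing $S$ by a connected cover, we may assume that $Z$ is framed.

\emph{Step 1: discs.} We show that $Z$ is constant along $B$ on $\Omega_{n+1}\times B$, for every open disc $B\subset S$. It suffices to take a closed disc $\{|t|\le1\}\subset S$ and to prove constancy along $\{|t|<1\}$.

The pushforward of $\cO_Z$ is a vector bundle of rank $N$ with an action of $\partial=d/dt$. For $x\in|\Omega_R|$ let $h(x)$ be minus the logarithm of its generic $\partial$-radius at the Gauss point of the $t$-disc over $\cH(x)$. Applying (DR) to the generic disc gives $0\le h\le c$. For each base point $x_0$, the cover splits over $\{x_0\}\times\{|t|\le1\}$, and hence over a neighbourhood of this set. So $h$ vanishes near $x_0$.

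Choose a skeleton $\Sigma$ of $\Omega_R$, a finite metric graph. We require its vertices to include the Gauss points of all the circles of Construction \ref{plumb}, and a zero of $h$ in each component of $\Omega_{n+1}$. Let $G_m$ be the matrix of $\partial^m/m!$ in a local basis over $\Omega_{R,M}$. Then
\[
h=\max\Big(0,\ \limsup_m\tfrac1m\log|G_m|\Big).
\]
By the slope formula, $\log|G_m|$ is convex along edges. Its value at a vertex not on the boundary of $\Omega_R$ is at most the average of its values at a fixed small distance along the adjacent edges. Both properties pass to $h$, and together they make $h$ continuous at such vertices. By (KX), the slopes of $h$ lie in $\frac1{N!}\ZZ$.

Suppose that $h$ does not vanish on $\Sigma\cap\Omega_{n+1}$. Then it has a positive slope somewhere in this set. By convexity it increases with slope at least $1/N!$ up to the end of that edge. If this vertex is not on the boundary, the averaging inequality provides another edge along which $h$ increases. Continuing, we reach the boundary of $\Omega_R$ along a path on which the slope is always at least $1/N!$. This contradicts $0\le h\le c$.

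So $h$ vanishes on the Shilov boundary of $\Omega_{n+1}$. Therefore, for every function $u$ on $Z$, the Taylor series
\[
\sum_m t^m\,(\partial^mu/m!)\big|_{t=0}
\]
converges over $\Omega_{n+1}\times\{|t|<1\}$. These series define a morphism of covers $Z_0\times\{|t|<1\}\to Z$. It is an isomorphism because it is one at $t=0$.

\emph{Step 2: the whole curve.} Since $|L^\times|=\mathbf R_{>0}$, the curve $S$ has no points of type $3$. So every $\xi\in|S|$ lies in the closure of an open disc $B$. Choose $b\in B(L)$ and apply Lemma \ref{sections} to the cover $\Isom(Z_b\times S,Z)$, with $\tau$ given by the framings. By Step 1 we have $|B|\subset S_{\Lambda_{n+1}}$. Hence $S_{\Lambda_n}$ is a neighbourhood of $\xi$. Thus every point of $|S|$ has a neighbourhood on whose $L$-points the isomorphism class is constant. The result follows because $|S|$ is connected and $S(L)$ is dense in it.
\end{proof}

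\section{Riemann Existence}

\begin{thm}\label{RET}
Let $n,N,R$ be as in Proposition \ref{liouville}. For every $(L,q)$ and every cover $Z$ of $\Omega_R$ of degree $N$, the restriction $Z|_{\Omega_n}$ extends to a cover of the algebraic curve $U_R$.
\end{thm}

\begin{proof}
We first extend $Z$ to a branched cover of $\overline\Omega_R$; compare \cite{Gar}. Choose $y\in\cO(Z)$ that generically generates this algebra over $\cO(\Omega_R)$. Let $P$ be its characteristic polynomial and $\Delta$ the discriminant. By Runge's theorem, rational functions on $\overline\Omega_R$ without poles on $\Omega_R$ are dense in $\cO(\Omega_R)$. They remain dense if we prescribe their image in the finite-dimensional algebra $\cO(\Omega_R)/\Delta^2$. So there is a monic polynomial $Q=P+\Delta^2P_1$ of degree $N$ with rational coefficients, where $P_1$ is as small as we like.

As $P'(y)$ divides $\Delta$, Newton's method gives a root $y+\Delta w$ of $Q$ in $\cO(Z)$ with $w$ small. This root is still a generic generator, since the difference of two conjugates of $y$ divides $\Delta$. The normalization $\overline Z$ of $\overline\Omega_R$ in the algebra defined by $Q$ therefore restricts to $Z$. Its branch points lie in the discs that were put back.

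We now move the branch points to the centres. Over $A=L\langle\lambda\rangle$, remove from $\overline\Omega_R\times\Spec A$ the centres and the sections $z=\lambda\beta$, where $z=\beta\neq0$ runs over the branch points. These sections are disjoint over $A[1/\lambda]$. By Remark \ref{hurwitz}, over some connected finite \'etale extension of $A[1/\lambda]$ there is a cover of their complement whose fibre at a point $b$ above $\lambda=1$ is $\overline Z$.

Let $A'$ be the normalization of $A$ in a further finite extension, sufficiently ramified above $\lambda=0$. By Abhyankar's lemma and purity of the branch locus, the cover extends to the whole complement of the sections over $A'$. Its fibre at a point $b'$ above $\lambda=0$ is a cover of $U_R$. No removed section meets $\Omega_R\times\cM(A')$, so Proposition \ref{liouville} applies. It identifies the fibres at $b$ and $b'$ over $\Omega_n$.
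\end{proof}

\chapter{Twisted Curves}\label{ch-twisted}

We keep the data of Construction \ref{plumb} and fix a degree $N$. In Section \ref{sec-equiv} we attach a finite invariant to a twisted curve and show that it is continuous. In Section \ref{sec-generic} we construct a path from any twisted curve to an untwisted one.

\section{Equivariant Covers}\label{sec-equiv}

\begin{defn}\label{def-twisted}
A \emph{$\Gamma$-field} is a field $L$ with an isometric action of $\Gamma$ that is trivial on $F$. A \emph{twisted curve} is a curve $\Omega(L,q)$, where $L$ is a $\Gamma$-field and $q_{\gamma e}=\gamma(q_e)$ for all $\gamma$ and $e$.

Write ${}^\gamma(-)$ for base change along $\gamma\colon L\to L$. For a twisted curve we have ${}^\gamma\Omega_\Lambda=\Omega_{\gamma\Lambda}$, and hence ${}^\gamma\Omega=\Omega$. An \emph{equivariant cover} is a cover $Z$ of $\Omega$ together with isomorphisms $\varphi_i\colon{}^{\sigma_i}Z\simeq Z$ for $i=1,\dots,r$.

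For a cover $Z$ of degree $N$ and a subgroup $G\subset S_N$, put $Z_G=\Isom(\{1,\dots,N\},Z)/G$. Sections of $Z_G$ are reductions of the structure group to $G$. Define
\begin{align*}
\mu(Z)&=\{G\subset S_N : Z_G\text{ has a }\Gamma\text{-invariant section}\},\\
I(L,q)&=\{\mu(Z) : Z\text{ an equivariant cover of degree }N\}.
\end{align*}
\end{defn}

\begin{rem}\label{selfglue}
Equivariant covers are determined by a bounded part of $\Omega$. Let $n\ge1$, let $Z$ be a cover of $\Omega_n$, and suppose given isomorphisms ${}^{\sigma_i}Z\simeq Z$ over $\Omega_{\Lambda_n\cap\sigma_i\Lambda_n}$. For each point of $\Omega$, the elements $\gamma$ such that $\Omega_{\gamma\Lambda_n}$ contains this point form a subtree. So the translates ${}^\gamma Z$ glue, with no cocycle condition, to an equivariant cover extending $Z$. In the same way, a section over $\Omega_n$ that is compatible with these isomorphisms extends to an invariant section.
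\end{rem}

\begin{prop}[Continuity]\label{continuity}\leavevmode
\begin{enumerate}[(1)]
\item If $L\subset L'$ is an extension of $\Gamma$-fields, then $I(L,q)=I(L',q)$.
\item Let $(L_j,q_j)$ be twisted curves, with limit $(L,q)$ along an ultrafilter. Then $I(L_j,q_j)=I(L,q)$ for almost all $j$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $R$ as in Theorem \ref{RET} for $n=3$. Let $H\to\TT_R$ be the cover that parametrizes framed covers of $U_R$ of degree $N$. Let $S\to\TT_{R+1}$ be the fibre product of $H$ and its translates by $\sigma_1,\dots,\sigma_r$. Over $S$ we have a framed cover $Z_0$ of $\Omega_3$ and framed covers $Z_i$ of $\Omega_{\sigma_i\Lambda_3}$. For a twisted curve $(L,q)$, a point $h\in H(L)$ above $q$ gives a point
\[
s(h)=(h,\sigma_1h,\dots,\sigma_rh)\in S(L),
\]
at which $Z_i={}^{\sigma_i}Z_0$.

A \emph{pattern} $\tau$ consists of bijections between the fibres of $Z_i$ and $Z_0$ at the base points in $\Lambda_3\cap\sigma_i\Lambda_3$, for each $i$. Because of the framings, these are just permutations, so there are finitely many patterns. For $n=2,3$ let $S^\tau_n\subset|S|$ be the locus where there are isomorphisms $Z_i\simeq Z_0$ over $\Omega_{\Lambda_n\cap\sigma_i\Lambda_n}$ that agree with $\tau$. By Lemma \ref{sections}, these sets are open and $\overline{S^\tau_3}\subset S^\tau_2$. We have two facts.
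\begin{enumerate}[(a)]
\item If $s(h)\in S^\tau_2$, Remark \ref{selfglue} produces an equivariant cover $Z(h,\tau)$ that agrees with $Z_0$ on $\Omega_2$.
\item By Theorem \ref{RET}, every equivariant cover is of the form $Z(h,\tau)$ with $s(h)\in S^\tau_3$.
\end{enumerate}
For a subgroup $G\subset S_N$, there are finitely many sections $\nu$ of $(Z_0)_G$ over the base points in $\Lambda_2$ that are compatible with $\tau$. For $n=1,2$ let $S^{\tau,G}_n$ be the locus where $(Z_0)_G$ has a section over $\Omega_n$ agreeing with one of these $\nu$. These sets are open, and $\overline{S^{\tau,G}_2}\subset S^{\tau,G}_1$. Two sections of a cover coincide if they do so at the base points. So Remark \ref{selfglue} gives a third fact.
\begin{enumerate}
\item[(c)] $G\in\mu(Z(h,\tau))\iff s(h)\in S^{\tau,G}_1\iff s(h)\in S^{\tau,G}_2$.
\end{enumerate}

For (1), the points $h$ above $q$ are the same over $L$ and over $L'$, and so are the images of the points $s(h)$ in $|S|$. The claim follows from (a), (b) and (c).

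For (2), Construction \ref{limits} identifies points $h$ above $q$ with families of points $h_j$ above $q_j$, and $s(h_j)$ converges to $s(h)$ in $|S|$. If $s(h)\in S^\tau_3$, then $s(h_j)\in S^\tau_3$ for almost all $j$. Conversely, if $s(h_j)\in S^\tau_3$ for almost all $j$, then $s(h)\in S^\tau_2$. In both cases $Z(h,\tau)$ and almost all $Z(h_j,\tau)$ are defined. The same argument applied to (c) gives $\mu(Z(h,\tau))=\mu(Z(h_j,\tau))$ for almost all $j$. Since there are finitely many patterns and finitely many possible values of $\mu$, the claim follows from (b).
\end{proof}

\section{Generic Extensions}\label{sec-generic}

Let $L$ be a $\Gamma$-field and $\rho>0$. Give $L(t_e:e\in E)$ the Gauss norm with all $|t_e|=\rho$, and let $\Gamma$ act by $\gamma(t_e)=t_{\gamma e}$. Let $\Phi$ be an algebraic closure, with an extension of the norm. Since $\Gamma$ is free, its action extends isometrically to $\Phi$. We call the completion of $\Phi$, with any such action, a \emph{generic extension of $L$ of radius $\rho$}.

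\begin{prop}\label{unique}
Any two generic extensions of $L$ of radius $\rho$ are isomorphic as $\Gamma$-fields, by an isomorphism that fixes $L$ and every $t_e$.
\end{prop}

\begin{proof}
After rescaling by an element of $F$ we may assume $\rho=1$. For a finite set $A\subset E$, let $\Phi_A\subset\Phi$ be the algebraic closure of $L(t_e:e\in A)$. Let $\Pi$ be the group of isometric automorphisms of $\Phi$ over $L(t_e:e\in E)$. It preserves each $\Phi_A$.

\emph{Claim.} Let $u$ be an isometric automorphism of $\Phi_A$ over $L(t_e:e\in A)$ that is trivial on $\Phi_{A'}$ for all $A'\subsetneq A$. Then $u$ extends to an element of $\Pi$ that is trivial on $\Phi_{A'}$ whenever $A'\not\supset A$.

The residue field of $F$ is infinite. So there is an ultrafilter on $F_{\le1}^{E\setminus A}$ along which no nonzero polynomial over the residue field of $\Phi_A$ vanishes. Write $(-)^*$ for the limit of a constant family of valued fields along this ultrafilter. The coordinate functions define elements $a_e\in F^*$, for $e\notin A$, whose residues are algebraically independent over the residue field of $\Phi_A$. Hence $t_e\mapsto a_e$ extends to an isometric $\Phi_A$-embedding $\Phi\hookrightarrow\Phi_A^*$. The automorphism $u^*$ of $\Phi_A^*$ fixes $L$ and the images of all $t_e$, so it preserves the image of $\Phi$. If $A'\not\supset A$, the image of $\Phi_{A'}$ lies in the algebraically closed subfield $\Phi_{A\cap A'}^*$, on which $u^*$ is trivial. This proves the claim.

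Now let $\alpha$ and $\alpha'$ be two extensions of the action. Both $\alpha(\gamma)$ and $\alpha'(\gamma)$ carry $\Phi_A$ onto $\Phi_{\gamma A}$. Suppose that they agree on $\Phi_A$ for all $\gamma$ and all $A$ with $\#A<m$. This holds for $m=1$.

Since $\Gamma$ is torsion-free and acts freely on $E$, it acts freely on the subsets of $E$ of cardinality $m$. For $A$ in a set of orbit representatives and $\gamma\in\Gamma$, put
\[
u_{\gamma A}=\alpha(\gamma)\,\alpha'(\gamma)^{-1}\big|_{\Phi_{\gamma A}}.
\]
Extend each $u_{\gamma A}$ by the claim, and let $u_m\in\Pi$ be the product of these extensions in some fixed order. The product makes sense because only finitely many factors are nontrivial on any $\Phi_{A'}$. The element $u_m$ is trivial on $\Phi_{A'}$ for $\#A'<m$, and it restricts to $u_{\gamma A}$ on $\Phi_{\gamma A}$. On the latter field we find
\[
u_m\,\alpha'(\delta)\,u_m^{-1}=\alpha(\delta\gamma)\,\alpha'(\delta\gamma)^{-1}\,\alpha'(\delta)\,\alpha'(\gamma)\,\alpha(\gamma)^{-1}=\alpha(\delta).
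\]
So $u_m\alpha'u_m^{-1}$ agrees with $\alpha$ on all $\Phi_A$ with $\#A\le m$. Replace $\alpha'$ by this conjugate and continue. The products $u_m\cdots u_1$ stabilize on each $\Phi_A$, and their limit conjugates the original $\alpha'$ into $\alpha$.
\end{proof}

\section{Untwisting}

Let $C'$ be the smooth projective curve over $F$ obtained from a single copy of $W$ by the gluings $z_iz_{-i}=p^2$. It is the quotient by $\Gamma$ of the twisted curve with $L=F$ and all $q_e=p^2$. So equivariant covers of that curve are covers of $C'$, and invariant sections are sections.

\begin{thm}\label{untwist}
For every twisted curve we have $I(L,q)=I(F,p^2)$.
\end{thm}

\begin{proof}
For $0<\rho\le|p|^2$ let $L_\rho$ be a generic extension of $L$ of radius $\rho$. Then $(L_\rho,q+t)$ is a twisted curve. By Proposition \ref{unique}, its invariant $I(\rho)$ does not depend on the choice of $L_\rho$. Put $I(0)=I(L,q)$.

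Let $\rho_j\to\rho$ in $[0,|p|^2]$, and form $\lim L_{\rho_j}$ along a non-principal ultrafilter. This $\Gamma$-field contains $L$ and the limits of the $t_e$. If $\rho=0$, these limits vanish. Otherwise they carry the Gauss norm of radius $\rho$, so the limit field contains a generic extension of radius $\rho$. By Proposition \ref{continuity}, $I(\rho_j)=I(\rho)$ for almost all $j$. So $I(\rho)$ is locally constant on the interval, and $I(L,q)=I(|p|^2)$.

For $\rho=|p|^2$, the elements $t'_e=q_e+t_e-p^2$ are again Gauss variables of radius $\rho$ permuted by $\Gamma$, and $q+t=p^2+t'$. The same argument, starting from the constant parameter $p^2$, therefore gives $I(|p|^2)=I(L,p^2)$. This equals $I(F,p^2)$ by Proposition \ref{continuity}(1).
\end{proof}

\chapter{Curves in Rigid Spaces}\label{ch-rigid}

Until Section \ref{sec-fg}, $X$ is a connected normal proper rigid space over $K$ of dimension $d\ge2$ with projective reduction. As $K$ is algebraically closed, the normalization of a formal model in a reduced space that is finite over its generic fibre is finite over the model and has reduced special fibre \cite[\S6.4]{BGR}. So we may fix a model $\fX$ whose special fibre $X_0$ is projective, reduced and of pure dimension $d$.

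\section{Linear Sections}

An ample line bundle on $X_0$ extends to $\fX/\varpi$ for some $\varpi\in K$ with $0<|\varpi|<1$. A $p$-power of it then extends to the nilpotent thickening $\fX/p^2$. Fix a resulting projective embedding of $\fX/p^2$.

\begin{const}[Moving maps near singular points]\label{taylor}
Choose an affine open $\Spf A\subset\fX$ that lies in an affine chart of the projective space and contains the generic points of $X_0$ and of its singular locus. Choose $y=(y_1,\dots,y_d)\in A^d$ \'etale at the generic points of $X_0$. The module $\widehat\Omega^1_A/\sum A\,dy_i$ is finitely generated and vanishes at those points. So there is $g\in A$, nonzero at each of them, such that $y$ is \'etale where $g\neq0$ and the derivations $g\partial_i=g\,\partial/\partial y_i$ preserve $A$. By induction, $g^{2|I|-1}\partial^I$ preserves $A$ for every multi-index $I\neq0$.

Let $f_0\colon\Spf B\to\Spf A$ be a map of $p$-adic formal schemes and let $u\in B^d$. By the Leibniz rule, the formula
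\[
f_u^*(b)=\sum_I\frac{p^{2|I|}}{I!}\,u^I\,f_0^*\big(g^{2|I|}\partial^Ib\big)
\]
defines a map $f_u\equiv f_0 \pmod{p^2}$, with $y\circ f_u=y\circ f_0+p^2f_0^*(g)^2u$. The coefficients with $|I|\ge2$ are divisible by $p^3$. So for $n\ge2$, replacing $u$ by $u+p^{n-2}w$ changes $f_u$ modulo $p^{n+1}$ by the derivation $p^n\sum w_i\,g^2\partial_i$.

Let $\cT$ be the vector bundle that is free on the $g^2\partial_i$ over $\Spec A/p$, and is the tangent bundle over the smooth locus of $\fX/p$ minus the closure of $\{g=0\}$. It is defined on an open subset of $\fX/p$ whose complement has codimension at least two.
\end{const}

\begin{const}[The curve $C$]\label{curve}
Let $m\ge3$ be an integer, to be fixed below. Choose $F\supset K$ as in Chapter \ref{ch-trees}, together with linear forms $\ell_{j,a}$ over $F_{\le1}$, for $1\le j\le d-1$ and $1\le a\le m$. We require the residues of all their coefficients to be algebraically independent over the residue field of $K$. For $\alpha\in\{1,\dots,m\}^{d-1}$ put
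\[
D_\alpha=\{\ell_{1,\alpha_1}=\dots=\ell_{d-1,\alpha_{d-1}}=0\}\subset\fX\otimes F_{\le1}/p^2,\qquad D=\coprod_\alpha D_\alpha .
\]
By Bertini's theorems \cite[\S6]{Jou}, $D_\alpha$ is a flat curve with reduced special fibre. It lies in the domain of $\cT$, and it is smooth wherever $\fX$ is.

We lift $D$ to a proper flat formal curve $\fC$ over $F_{\le1}$. Over $\Spf A$ the same equations define a lift $\fU$, with a map $f_0\colon\fU\to\Spf A$. The finitely many remaining points lie in a smooth affine open of $D$ that misses $\{g=0\}$. Lift this open set and glue it to $\fU$, using the uniqueness of lifts of smooth affine schemes.

The generic fibre $C$ of $\fC$ is smooth. To see this on $\fU$, treat the constant terms of the $\ell_{j,\alpha_j}$ as parameters. Then each piece of the generic fibre of $\fU$ is a geometric fibre, over the Gauss point of a polydisc, of a map from a normal affinoid. In characteristic zero such a fibre is normal \cite[\S6.3]{Duc}.

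If $\alpha$ and $\beta$ differ in exactly one entry, then $D_\alpha\cap D_\beta$ is a finite disjoint union of sections, and these lie over generic points of $X_0$. Each of them gives a pair of points $x\in D_\alpha$ and $x'\in D_\beta$, which we call \emph{ports}. All ports are distinct in the special fibre of $D$. Number the pairs as $x_{\pm1},\dots,x_{\pm r}$. Lift each port $x$ to a section of $\fU$ and choose a local equation $z_x$ for it. The residue discs of the ports, with these coordinates, are data as in Construction \ref{plumb}. Let $\fC^\circ\subset\fC$ be the complement of the ports.
\end{const}

Near a port $x$, identify $\cT$ with $\cO^d$ by the basis $\partial_1,\dots,\partial_d$. Let $v_x\in(F_{\le1}/p)^d$ be the derivative of $y\circ f_0$ with respect to $z_x$ at $x$. Let $\cT^+$ be the vector bundle on $\fC/p$ whose sections are the sections of $\cT$ away from the ports that have, at each port $x$, an expansion
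\[
\kappa\,\frac{v_{x'}}{z_x}+w+O(z_x),\qquad \kappa\in F_{\le1}/p,\quad w\in(F_{\le1}/p)^d .
\]
For such a section put $\lambda_x=(\kappa,w)$.

\begin{lemma}\label{positive}
If $m$ is large, then $H^1(\cT^+)=0$, the module $H^0(\cT^+)$ is finite free and commutes with base change, and each map $\lambda_x\colon H^0(\cT^+)\to(F_{\le1}/p)^{d+1}$ is surjective.
\end{lemma}

\begin{proof}
The kernel of $\lambda_x$ on $\cT^+$ is the vector bundle obtained from $\cT(-x)$ by allowing the above poles at the other ports. By cohomology and base change, it suffices to show that this bundle has no $H^1$ on the special fibre of $D_\alpha$, for every $\alpha$ and every port $x\in D_\alpha$. The dimension of $H^1(\cT(-x))$ there is bounded by a number $h$ that does not depend on $m$, $\alpha$ or $x$.

We allow the poles one hyperplane at a time. Let $\cF$ be the bundle obtained so far, and suppose $H^1(\cF)\neq0$. By duality there is a nonzero map $\theta\colon\cF\to\omega$ to the dualizing sheaf. We may take it to be defined over the algebraically closed field generated by the hyperplanes used so far, including those that define $D_\alpha$ and $x$. It is nonzero at the generic point of some component.

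At that point the tangent space of $X_0$ is spanned by the tangent planes of the $d-1$ surfaces obtained by omitting one equation $\ell_{j,\alpha_j}$. So $\theta$ is nonzero on the $j$-th plane, for some $j$. An unused hyperplane $\ell_{j,a}$ meets the component at a generic point $x_1$, and cuts the $j$-th plane at $x_1$ in a generic line. This line is spanned by $v_{x_1'}$. Hence $\theta$ does not extend once we allow poles at the ports cut out by $\ell_{j,a}$, and the dimension of $H^1$ drops. So $m\ge h+2$ suffices.
\end{proof}

From now on we fix such an $m$.

\section{Lifting}

\begin{prop}\label{lifting}
There is a twisted curve $\Omega=\Omega(L,q)$ and a $\Gamma$-equivariant map $f\colon\Omega\to X_L$ with the following property. The restriction of $f$ to the generic fibre of $\fC^\circ_{L_{\le1}}$ in $1\cdot W$ comes from a map $\fC^\circ_{L_{\le1}}\to\fX$, which agrees with $D\to\fX$ modulo $p^2$.
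\end{prop}

\begin{proof}
Let $n\ge2$. An \emph{$n$-solution} over a $\Gamma$-field $L$ consists of elements $q_e\in p^2L_{\le1}/p^n$, for $e\in E$, and maps
\[
f_\gamma\colon\fC^\circ\otimes L_{\le1}/p^n\to\fX,\qquad\gamma\in\Gamma,
\]
subject to two conditions. First, $f_\gamma$ agrees with $D\to\fX$ modulo $p^2$, and it has the form $f_u$ on $\fU\cap\fC^\circ$. Second, for $e=(\gamma,i)$, expand $y\circ f_\gamma=\sum a_kz_i^k$ at $x_i$ and $y\circ f_{\gamma\sigma_i}=\sum b_kz_{-i}^k$ at $x_{-i}$. We require
\begin{equation}\label{match}
a_0=b_0,\qquad a_{-k}=b_k\,q_e^k,\qquad b_{-k}=a_k\,q_e^k\qquad(k\ge1).
\end{equation}
A solution is \emph{invariant} if $q_{\gamma e}=\gamma(q_e)$ and $f_\gamma={}^\gamma f_1$. The map $D\to\fX$ with $q=0$ is an invariant $2$-solution over $F$. We show that an invariant $n$-solution lifts to an invariant $(n+1)$-solution over a larger $\Gamma$-field.

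\emph{Step 1: one copy.} Choose an invariant lift $\tilde q$ of $q$, and write a general lift as $\tilde q_e+p^n\kappa_e$. Modulo $p^{n+1}$, the product $b_k\tilde q_e^k$ does not depend on the lift of $b_k$. Replacing $\tilde q_e$ by $\tilde q_e+p^n\kappa_e$ changes this product only for $k=1$, and then by $p^n\kappa_ev_{x_{-i}}$.

Let $P_\gamma$ be the set of the following data: a lift of $f_\gamma$ that satisfies the first condition, and scalars $\kappa_x\in L_{\le1}/p$, such that the principal part of $y\circ f_\gamma$ at each port $x$ is
\[
\sum_{k\ge1}b_k\,\tilde q_e^k\,z_x^{-k}+p^n\kappa_x\,v_{x'}\,z_x^{-1}.
\]
Here $e$ is the edge at $x$, and the $b_k$ are the coefficients on its other side. Such data exist locally on $\fC$. On $\fU$ we lift $u$, and near a port we correct the principal part using that $g$ is invertible there. Elsewhere $\fX$ is smooth. By Construction \ref{taylor}, the local data form a torsor under $\cT^+$. By Lemma \ref{positive}, $P_\gamma$ is therefore a nonempty torsor under $H^0(\cT^+)\otimes L_{\le1}/p$.

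\emph{Step 2: the tree.} Choose an origin in $P_1$ and transport it to each $P_\gamma$. It remains to impose $\kappa_{x_i}=\kappa_{x_{-i}}$ and $a_0=b_0$ along each edge. So the lifts of the solution are the families $(s_\gamma)$ in $H^0(\cT^+)\otimes L_{\le1}/p$ that satisfy
\begin{equation}\label{linear}
\lambda_{x_i}(s_\gamma)-\lambda_{x_{-i}}(s_{\gamma\sigma_i})=\gamma(c_i),\qquad(\gamma,i)\in E,
\end{equation}
for certain constants $c_i\in(L_{\le1}/p)^{d+1}$. This description remains valid over extensions of $L$.

Lift $H^0(\cT^+)$ to a free $F_{\le1}$-module, the $\lambda_x$ to linear maps, and the $c_i$ to $L_{\le1}^{d+1}$. The lifted maps are still surjective. Let $B$ be the $L_{\le1}$-algebra generated by the coordinates of all $s_\gamma$, modulo the lifted equations \eqref{linear}. Then $B$ is a polynomial ring. Indeed, $s_1$ can be chosen freely, and as we move away from $1$ in the tree, each new $s_\gamma$ is constrained only by the value of a single surjective map $\lambda_x$.

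The group $\Gamma$ acts semilinearly on $B$ by permuting the $s_\gamma$. It preserves the Gauss norm, because $B$ is the unit ball of that norm. Since $\Gamma$ is free, the action extends to the completed algebraic closure $L'$ of the fraction field of $B$. The tautological point over $L'$ is an invariant $(n+1)$-solution.

When $n=2$, the scalar $\kappa_{(1,i)}$ is an affine function of the free variables $s_1$ with unimodular linear part. So it is a unit, and it remains one after adding any element of $L_{\le1}$. Hence each $q_e$ is $p^2$ times a unit.

\emph{Step 3: the limit.} Iterate, and let $L$ be the completed union of the fields obtained. We get a twisted curve $\Omega(L,q)$ and maps $f_\gamma={}^\gamma f_1\colon\fC^\circ_{L_{\le1}}\to\fX$ that satisfy \eqref{match}.

On a Zariski neighbourhood of a port, $y\circ f_\gamma$ is the sum of its principal part $\sum b_kq_e^kz^{-k}$ and a regular function congruent to $y\circ f_0$ modulo $p^2$. The principal part converges on $|z|\ge|p|$, where it has norm at most $|p|$. So $y\circ f_\gamma$ extends to this region and stays within $|p|$ of $y\circ f_0$. As $y$ is \'etale near the image of the port, $f_\gamma$ extends to $\gamma W$.

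On a gluing circle, the two maps land in the same residue polydisc of $X_L$, on which $y$ is a system of coordinates. By \eqref{match} they agree under $z_iz_{-i}=q_e$. So they glue to the required map $f$.
\end{proof}

\section{The Lefschetz Property}

\begin{prop}\label{lefschetz}
Let $Z$ be a cover of $X$. If $f^*Z$ has a section over $1\cdot W$, then $Z$ has a section.
\end{prop}

\begin{proof}
Let $\fZ$ be the normalization of $\fX$ in $Z$, with reduced special fibre $Z_0$. Fix $\alpha$. Let $\fC'$ be the part of $\fC^\circ_{L_{\le1}}$ that lifts an open subset of $D_\alpha$, and let $C_0$ be its special fibre. Since $C_0$ is reduced, the power-bounded functions on the generic fibre are the functions on $\fC'$. So the section gives a lift $\tilde f\colon\fC'\to\fZ$ of $f$.

The curve $C_0$ is an open subset of a geometric generic linear section of $X_0$. It is flat over $X_0$, because the incidence variety is. Only points over generic points of $X_0$ were removed, so its image contains every point of codimension at most one.

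\emph{Codimension zero.} Let $\eta$ be a generic point of $X_0$. We claim that its residue field $k(\eta)$ is algebraically closed in the function field of the component of $C_0$ above it. A nontrivial separable extension cannot embed there, since by Bertini's theorem the preimage of a generic linear section in the corresponding variety is geometrically irreducible. An element $b\in k(\eta)$ that is not a $p$-th power cannot acquire a $p$-th root there, since $db\neq0$ and $C_0$ has a generic tangent direction. This proves the claim.

So $\tilde f$ sends the generic point of this component to a generic point of $Z_0$ with residue field $k(\eta)$. Near that point $Z_0\to X_0$ is an open immersion, and by flatness over $K_{\le1}$ so is $\fZ\to\fX$. We obtain a section $s$ of $\fZ$ over a dense open subset of $\fX$, with $\tilde f=s\circ f$ over this subset.

\emph{Codimension one.} Let $\delta$ be a point of codimension one in $X_0$. Choose an affine neighbourhood $\Spf A'$ of $\delta$, with special fibre $\Spec A'_0$, and an element $h\in A'$. We can arrange that $s$ is defined where $h\neq0$, and that $\delta$ is the only associated point of $A'_0/h$. Let $b$ be a function on $\fZ$ over $\Spf A'$. We must show that $s^*b\in A'\langle1/h\rangle$ lies in $A'$.

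The algebra $A'/(h,p)$ is flat and finitely presented over $K_{\le1}/p$. It is therefore a free module, by descent to an artinian subring. Filtering by powers of $h$ shows that $A'\langle1/h\rangle/A'$ is the completion of a free $K_{\le1}$-module. So if $s^*b\notin A'$, we can write
\[
s^*b=a+\varpi b',\qquad a\in A',\quad 0\ne\varpi\in K_{\le1},
\]
where $b'\in A'\langle1/h\rangle$ has reduction $\bar b'\notin A'_0$.

The pullback $f^*s^*b=\tilde f^*b$ has no pole along $h=0$. On $\fC'$ the module of polar parts along $h=0$ is torsion-free, so $f^*b'$ has no pole either. Thus $\bar b'$ becomes regular on $C_0$. By faithful flatness it is regular at $\delta$, and hence lies in $A'_0$. This is a contradiction.

\emph{Higher codimension.} The section $s$ is now defined outside a closed subset of codimension at least two in $X_0$. We use the Hartogs property: functions extend across the tube of such a subset. To check it, choose a Noether normalization $K\langle T_1,\dots,T_d\rangle\to A'[1/p]$ of an affine piece. The normal ring $A'[1/p]$ is a reflexive module, and hence the kernel of a map of finite free modules. This reduces the property to formal affine space, where it holds modulo each power of $p$. So the functions $s^*b$ extend, and they define a section of $Z$ over $X$.
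\end{proof}

\section{Finite Generation}\label{sec-fg}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose first that $X$ is normal. If $\dim X\le1$ it is algebraic, and the result is classical. Otherwise take the curve $C$ of Construction \ref{curve}, the map $f\colon\Omega\to X_L$ of Proposition \ref{lifting}, and the projective curve $C'$ of Theorem \ref{untwist}. Let $g'$ be the sum of the genera of the components of $C'$. None of these choices involves a cover of $X$.

Let $G$ be a finite quotient of $\pi_1(X)$. Put $N=\#G$, embed $G$ in $S_N$ by the regular representation, and let $Z$ be the corresponding cover of degree $N$. For a subgroup $G'\subset S_N$, the cover $Z_{G'}$ has a section exactly when $G'$ contains a conjugate of $G$. By Proposition \ref{lefschetz},
\[
\mu(f^*Z)=\{G'\subset S_N: G'\text{ contains a conjugate of }G\}.
\]
By Theorem \ref{untwist} there is a cover $Z'$ of $C'$ whose structure group reduces to exactly these subgroups.

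Choose a reduction of $Z'$ to $G$. It gives a homomorphism to $G$ from the fundamental group of each component of $C'$. The structure group of $Z'$ reduces further to the subgroup generated by the images, so this subgroup is all of $G$. In characteristic zero, the fundamental group of a smooth projective curve of genus $g$ has $2g$ generators. Hence $G$ has $2g'$ generators. This bound holds for every finite quotient, so by compactness $\pi_1(X)$ is topologically generated by $2g'$ elements.

In general, let $X^\nu\to X$ be the normalization. Its components have projective reduction. Choose base points on the finitely many components of $X^\nu$ and of $X^\nu\times_XX^\nu$, and paths joining their images. Each component of $X^\nu\times_XX^\nu$ then defines a loop in $X$. Let $\pi'\subset\pi_1(X)$ be the closed subgroup generated by these loops and by the fundamental groups of the components of $X^\nu$. It is finitely generated.

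A point fixed by $\pi'$ in the fibre of a cover gives a section over $X^\nu$ whose two pullbacks to $X^\nu\times_XX^\nu$ agree. Such a section descends along the finite surjection $X^\nu\to X$. So $\pi'$ is contained in no proper open subgroup, and $\pi'=\pi_1(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Let $e$ be the number of generators of $\pi_1(X)$. A continuous homomorphism to $S_N$ is determined by its values on the generators, and so is a continuous $1$-cocycle. This gives (1) and (2). For $Y$ over a finite extension $K_0$ of $\QQ_p$, use the exact sequence
\[
\pi_1(Y_{\mathbf C_p})\to\pi_1(Y)\to\operatorname{Gal}(\overline{K_0}/K_0)\to1
\]
and the finite generation of the Galois group \cite{Jan}.
\end{proof}

\end{document}
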